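\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}

\begin{document}

\title[Balls are extremal at fixed frequency]{The Brezis--Nirenberg threshold and point interactions\\ at fixed fundamental frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Weyl function; point interactions; Sobolev inequality with remainder; Faber--Krahn inequality; fundamental gap}

\begin{abstract}
We compare a domain $\Omega$ with the ball that has the same first Dirichlet eigenvalue $\lambda_1(\Omega)$, instead of the same volume. We prove that the Faber--Krahn inequality for Schr\"odinger operators with attractive potentials holds with this smaller ball. It follows that on every open subset of $\R^3$ the sharp Sobolev inequality admits the remainder $\frac14\lambda_1(\Omega)\|u\|_2^2$. The constant $\frac14$ is optimal, and among smooth bounded domains only balls attain it. In dimensions two and three we then show that the radius of the ball having the same Weyl function as $\Omega$ at a given energy increases with the energy. This answers two questions of Lotoreichik and Michelangeli on point interactions. The centred ball is the only minimizer in their Faber--Krahn inequality. For every coupling, it is also the only maximizer of the fundamental gap at a given principal eigenvalue.
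\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In dimension three the sharp Sobolev inequality on a bounded domain can be improved by an $L^2$ term. Let $S=3(\pi/2)^{4/3}$, and let $\lambda_*(\Omega)$ be the largest $\lambda$ such that
\begin{equation*}
\|\nabla u\|_2^2\geq S\|u\|_6^2+\lambda\|u\|_2^2,\qquad u\in H_0^1(\Omega).
\end{equation*}
Above this threshold, and up to $\lambda_1(\Omega)$, the equation $-\Delta u=\lambda u+u^5$ has a positive solution obtained by minimization. Brezis and Nirenberg \cite{BN} found that $\lambda_*=\lambda_1/4$ for a ball. By symmetrization they deduced that $\lambda_*(\Omega)\geq\lambda_1(\Omega^*)/4$, where $\Omega^*$ is the ball of the same volume. Druet \cite{Druet} proved the conjecture of Brezis \cite{Brezis} that $\lambda_*$ is determined by the sign of the regular part of the Green function of $-\Delta-\lambda$. For estimates in terms of the harmonic radius, see \cite{BF}. These results leave open whether the ratio $1/4$ is a lower bound for $\lambda_*/\lambda_1$ on all domains. The bound by symmetrization is strictly weaker except for balls, tends to zero on long cylinders, and gives nothing when the volume is infinite.

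The same regular part governs the Dirichlet Laplacian with a point interaction \cite{BFM}. Exner and Mantile \cite{EM} studied how its principal eigenvalue depends on the centre. Lotoreichik and Michelangeli \cite{LM} showed that, at fixed volume, this eigenvalue is minimized by the ball with the interaction at its centre. The open questions listed in \cite[Section~1]{LM} include the uniqueness of the minimizer and the optimization of the fundamental gap.

Our starting point is the method of Noja and Raso Stoia \cite{NRS}. They reduce the eigenvalue problem to the scalar equation $\alpha=M_y^\Omega(E)$, where the Weyl function $M_y^\Omega$ is the regular part of the Green function at the centre $y$. They then obtain sharp bounds by comparing $M_y^\Omega$ with the explicit Weyl functions of balls and their complements. Their comparison rests on inclusion of domains. We show that inclusion can be replaced by spectral information at a single energy. Write $B_\Omega$ for the ball centred at the origin with $\lambda_1(B_\Omega)=\lambda_1(\Omega)$, and $R_\Omega$ for its radius. The results are the following.

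\begin{enumerate}
\item In every dimension $d\geq2$, for every bounded $V\geq0$ with symmetric decreasing rearrangement $V^*$,
\begin{equation*}
\inf\sigma(-\Delta_D^\Omega-V)\geq\inf\sigma(-\Delta_D^{B_\Omega}-V^*);
\end{equation*}
see Theorem~\ref{thm:potential}. The classical inequality has the larger ball $\Omega^*$ on the right.

\item For $d=2,3$, let $R_y(E)$ be the radius of the ball whose Weyl function, at its centre and at energy $E$, equals $M_y^\Omega(E)$. Unless $\Omega$ is a ball centred at $y$, the function $R_y$ is strictly increasing on $(-\infty,\lambda_1(\Omega))$ and stays below $R_\Omega$; see Theorem~\ref{thm:radius}.

\item Every open set $\Omega\subset\R^3$ satisfies
\begin{equation*}
\lambda_*(\Omega)\geq\tfrac14\lambda_1(\Omega).
\end{equation*}
For a smooth bounded domain, equality holds only for a ball; see Theorem~\ref{thm:BN}.

\item The inequality of \cite{LM} holds with $B_\Omega$ in place of $\Omega^*$, and its minimizer is unique. At given coupling and principal eigenvalue, the second eigenvalue is maximal exactly for the centred ball; see Theorems~\ref{thm:FK} and~\ref{thm:gap}.
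\end{enumerate}

Several classical ideas enter the proofs. The value $R_y(0)$ is the harmonic radius, and the inequality $R_y(0)\leq R_\Omega$ is Hersch's theorem on harmonic transplantation \cite{Hersch}. Our argument for $E\leq0$ extends his. Comparison with the ball of the same eigenvalue goes back to Chiti \cite{Chiti}. The monotonicity of an equivalent radius in a spectral parameter is an idea of Kohler-Jobin \cite{KJ1,KJ2}, who used it for torsion-type problems; see also \cite{Brasco}. Level-set estimates for Green functions in terms of the volume are due to Bandle \cite{Bandle}. The additional step here is to match the level sets of $\Omega$ and of the ball by the value of a Riccati function, and neither by height nor by volume. This is what makes positive energies accessible. We do not know whether the inequality in (3) has been stated in print as a conjecture.

Section~\ref{sec:prelim} fixes the notation and recalls the Weyl function. Section~\ref{sec:potential} treats regular potentials, and Section~\ref{sec:radius} proves the monotonicity of $R_y$. The sharp inequalities are deduced in Section~\ref{sec:sharp}. Appendix~\ref{app} contains a Gronwall lemma and the computations for the ball.

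\section{Preliminaries}\label{sec:prelim}

\subsection{Level sets}
A domain is a connected open set. We denote by $\lambda_n(\Omega)$ the Dirichlet eigenvalues. For a general open set, $\lambda_1(\Omega)$ is the bottom of the spectrum. We put
\begin{equation*}
A(r):=|\partial B_r|^2,
\end{equation*}
where $B_r\subset\R^d$ is the ball of radius $r$ centred at the origin.

Let $\Omega$ be a bounded domain and let $f=|u|$, where $u$ is real analytic and nonconstant in $\Omega$ and tends to zero at $\partial\Omega$. We also allow one point $y\in\Omega$ at which $u\to+\infty$. For $0<t<\sup f$ define $\mu(t)$ and $r(t)$ by
\begin{equation*}
\mu(t):=|\{f>t\}|=|B_{r(t)}|.
\end{equation*}
At regular values $t$, which form a set of full measure, let
\begin{equation*}
m(t):=\int_{\{f=t\}}|\nabla f|^{-1},\qquad \Phi(t):=\int_{\{f=t\}}|\nabla f|.
\end{equation*}
The critical set of $u$ is a null set. The coarea formula therefore gives
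\begin{equation}\label{eq:coarea}
\int_\Omega F(f)\,dx=\int Fm\,dt,\qquad \int_\Omega|\nabla F(f)|^2\,dx=\int (F')^2\Phi\,dt .
\end{equation}
In particular, $\mu$ is absolutely continuous with $\mu'=-m<0$ almost everywhere, and so its inverse is absolutely continuous. The Cauchy--Schwarz and isoperimetric inequalities give
\begin{equation}\label{eq:iso}
m(t)\Phi(t)\geq A(r(t)).
\end{equation}
If equality holds at a regular value, then $\{f>t\}$ is a ball and $|\nabla f|$ is constant on its boundary.

\subsection{The Weyl function}\label{sec:weyl}
Whenever the Weyl function appears, $d\in\{2,3\}$, $\Omega$ is a bounded Lipschitz domain, and $y\in\Omega$. Set $N(r)=1/(4\pi r)$ if $d=3$ and $N(r)=-(2\pi)^{-1}\log r$ if $d=2$. For $E<\lambda_1(\Omega)$, let $g_E$ be the Dirichlet Green function of $-\Delta-E$ with pole $y$. It is positive and analytic in $\Omega\setminus\{y\}$ and vanishes continuously on $\partial\Omega$. Near $y$, the function $g_E-N(|\cdot-y|)$ is Lipschitz, and the Weyl function is defined by
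\begin{equation}\label{eq:pole}
g_E(x)=N(|x-y|)+M_y^\Omega(E)+O(|x-y|).
\end{equation}

We use the following standard facts; see \cite{BFM,LM,NRS}. The function $M_y^\Omega$ is real analytic, maps $(-\infty,\lambda_1(\Omega))$ onto $\R$, increases under inclusion of domains, and satisfies
\begin{equation}\label{eq:derivative}
\frac{d}{dE}M_y^\Omega(E)=\|g_E\|_2^2>0 .
\end{equation}
The point interaction with coupling $\alpha\in\R$ is the self-adjoint operator associated with the form
\begin{equation}\label{eq:form}
\mathfrak h_\alpha[u]=E\|u\|_2^2+\|\nabla w\|_2^2-E\|w\|_2^2+\bigl(\alpha-M_y^\Omega(E)\bigr)|\xi|^2,
\qquad u=w+\xi g_E,
\end{equation}
where $w\in H_0^1(\Omega)$ and $\xi$ is a scalar. The form does not depend on the choice of $E<\lambda_1(\Omega)$. We write $e_n(\alpha;\Omega,y)$ for its eigenvalues. The principal eigenvalue $e_1$ is the unique solution $E<\lambda_1(\Omega)$ of
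\begin{equation*}
M_y^\Omega(E)=\alpha .
\end{equation*}
Since $\mathfrak h_\alpha$ extends the Dirichlet form, $e_n(\alpha;\Omega,y)\leq\lambda_n(\Omega)$.

\subsection{The ball and the equivalent radius}
For the Weyl function $M_R:=M_0^{B_R}$ of the centred ball, separation of variables gives, with $E=k^2$,
\begin{equation}\label{eq:ball}
M_R(k^2)=
\begin{cases}
-\dfrac{k\cot kR}{4\pi},&d=3,\\[2ex]
-\dfrac{\log(k/2)+\gamma_{\mathrm E}}{2\pi}+\dfrac{Y_0(kR)}{4J_0(kR)},&d=2.
\end{cases}
\end{equation}
Both expressions are meromorphic in $E$. Their derivatives in $R$ are $k^2/(4\pi\sin^2kR)$ and $1/(2\pi RJ_0(kR)^2)$, which are positive at every real $E$ that is not a pole. We denote by $\nu_n(\alpha,R)$ the $n$-th eigenvalue of $\mathfrak h_\alpha$ restricted to radial functions on $B_R$, with $y=0$.

\begin{lemma}\label{lem:ball}
The following assertions hold.
\begin{enumerate}
\item[(i)] $e_1(\alpha;B_R,0)=\nu_1(\alpha,R)$ and $e_2(\alpha;B_R,0)=\min\{\lambda_2(B_R),\nu_2(\alpha,R)\}$. Moreover, $\nu_2(\alpha,R)>\lambda_1(B_R)$.
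\item[(ii)] Each $\nu_n(\alpha,R)$ is strictly decreasing in $R$.
\item[(iii)] If $\nu_1(\alpha,R)\geq0$, then $\nu_2(\alpha,R)\geq\lambda_2(B_R)$.
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{app}.

\begin{definition}
For $E<\lambda_1(\Omega)$, the \emph{equivalent radius} $R_y(E)$ is the unique $R>0$ such that
\begin{equation*}
E<\lambda_1(B_R),\qquad M_R(E)=M_y^\Omega(E).
\end{equation*}
\end{definition}

This radius exists because $M_R(E)$ is strictly increasing in $R$ and tends to $-\infty$ as $R\downarrow0$. If $E>0$, it tends to $+\infty$ as $\lambda_1(B_R)\downarrow E$. If $E\leq0$, it is at least $M_y^\Omega(E)$ as soon as $\Omega\subset y+B_R$.

\section{Regular potentials}\label{sec:potential}

In this section $d\geq2$ is arbitrary. Radial functions are written as functions of the volume $v=|B_{|x|}|$, and $a_0(v):=A(r)$ when $v=|B_r|$. Thus $a_0(v)$ is a constant multiple of $v^{2-2/d}$, and the radial Laplacian is $\psi\mapsto(a_0\psi')'$. For a bounded $V\geq0$, we let $V^\sharp$ be its nonincreasing rearrangement on $(0,\infty)$ and put $V^*(x):=V^\sharp(|B_{|x|}|)$.

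\subsection{Two Riccati functions on the ball}
Fix a centred ball $B$. Let $\lambda=\lambda_1(B)$, and let $E_0$ be the lowest D irichlet eigenvalue of $-\Delta-V^*$ on $B$. Let $\varphi$ and $\psi$ be the corresponding positive eigenfunctions. On $(0,|B|)$ set
\begin{equation*}
W:=E_0+V^\sharp,\qquad \zeta_0:=-a_0\varphi'/\varphi,\qquad q:=-a_0\psi'/\psi .
\end{equation*}
Both $\zeta_0$ and $q$ are $O(v)$ at zero, and
\begin{equation}\label{eq:riccati-ball}
\zeta_0'=\lambda+\zeta_0^2/a_0,\qquad q'=W+q^2/a_0 .
\end{equation}
The function $\zeta_0$ is an increasing bijection from $[0,|B|)$ onto $[0,\infty)$.

\begin{lemma}\label{lem:sign}
One has $W\zeta_0^2\leq\lambda q^2$ on $(0,|B|)$.
\end{lemma}

\begin{proof}
The Wronskian identity reads
\begin{equation*}
\varphi\psi\,(q-\zeta_0)(v)=\int_0^v(W-\lambda)\varphi\psi .
\end{equation*}
The integral vanishes at $v=|B|$. Since $W$ is nonincreasing, the integral is nonnegative for all $v$. Hence $q\geq\zeta_0$, which proves the claim wherever $W\leq\lambda$.

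Suppose that $c:=W(v_1)/\lambda>1$. On $(0,v_1)$, \eqref{eq:riccati-ball} gives
\begin{equation*}
(q-c\zeta_0)'\geq\frac{q^2-c\zeta_0^2}{a_0}\geq\frac{q+c\zeta_0}{a_0}\,(q-c\zeta_0).
\end{equation*}
The coefficient is $O(v^{2/d-1})$, so Lemma~\ref{lem:gronwall} yields $q(v_1)\geq c\zeta_0(v_1)$. At $v_1$ we obtain $\lambda q^2\geq\lambda c^2\zeta_0^2\geq W\zeta_0^2$.
\end{proof}

\subsection{Comparison at fixed frequency}

\begin{theorem}\label{thm:potential}
Let $\Omega\subset\R^d$ be open with $\lambda_1(\Omega)>0$, and let $V\geq0$ be bounded and measurable on $\Omega$. Let $E_0$ be the lowest Dirichlet eigenvalue of $-\Delta-V^*$ on $B_\Omega$. Then
\begin{equation}\label{eq:potential}
\int_\Omega|\nabla u|^2-\int_\Omega Vu^2\geq E_0\int_\Omega u^2,\qquad u\in H_0^1(\Omega).
\end{equation}
\end{theorem}

\begin{proof}
Put $B=B_\Omega$ and $\lambda=\lambda_1(\Omega)$. By density, and by summing over components, it suffices to treat $u\in H_0^1(D)$, where $D\Subset\Omega$ is a smooth bounded domain. Since $D$ can be enlarged inside $\Omega$, we have $\lambda_1(D)>\lambda$. Again by density, we may assume that $u$ is a nonzero finite combination of Dirichlet eigenfunctions of $D$. Then \eqref{eq:coarea} and \eqref{eq:iso} apply to $f=|u|$.

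Let $L=|D|$, let $f^\sharp$ be the inverse of $\mu$ on $[0,L]$, and put $a:=(m\Phi)\circ f^\sharp$. Then $a\geq a_0$ almost everywhere, and
\begin{equation}\label{eq:string}
\int_D|\nabla F(f)|^2\,dx=\int_0^La\,\bigl((F\circ f^\sharp)'\bigr)^2\,dv .
\end{equation}

We first construct a Riccati function for the coefficient $a$. Since $v/a(v)$ is integrable, the system
\begin{equation*}
p'=-J/a,\qquad J'=\lambda p,\qquad p(0)=1,\quad J(0)=0
\end{equation*}
is equivalent to a Volterra equation and has a solution on $[0,L]$. We claim that $p>0$ on $[0,L]$. If $v_1\leq L$ were its first zero, integration by parts would give
\begin{equation*}
\int_0^{v_1}a(p')^2=\lambda\int_0^{v_1}p^2.
\end{equation*}
Define $F(t)=p(\mu(t))$ when $\mu(t)\leq v_1$, and $F(t)=0$ otherwise. The function $F$ is absolutely continuous, with $F(0)=0$ and $\int(F')^2\Phi<\infty$. Truncating $F'$ shows that $F(f)\in H_0^1(D)$. By \eqref{eq:string}, its Rayleigh quotient equals $\lambda<\lambda_1(D)$, which is impossible.

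Thus $\zeta:=J/p$ is bounded, nonnegative and $O(v)$ at zero, and
\begin{equation*}
\zeta'=\lambda+\zeta^2/a .
\end{equation*}
For $v<\min\{L,|B|\}$ we have $(\zeta_0-\zeta)'\geq a_0^{-1}(\zeta_0+\zeta)(\zeta_0-\zeta)$. Hence $\zeta\leq\zeta_0$ there, by Lemma~\ref{lem:gronwall}.

We now match the two problems through the values of these functions. Define $s\colon[0,L]\to[0,|B|)$ by
\begin{equation*}
\zeta_0(s(v))=\zeta(v).
\end{equation*}
Then $s$ is absolutely continuous, $s'>0$ almost everywhere, and $s(v)\leq v$. In particular, $b:=a_0\circ s\leq a$. Let $Q:=q\circ s$. By \eqref{eq:riccati-ball},
\begin{equation*}
Q'=\Bigl(W(s)+\frac{Q^2}{b}\Bigr)\frac{\lambda+\zeta^2/a}{\lambda+\zeta^2/b}.
\end{equation*}
Therefore, by Lemma~\ref{lem:sign},
\begin{equation*}
Q'-W(s)-\frac{Q^2}{a}
=\frac{\lambda Q^2-W(s)\zeta^2}{\lambda+\zeta^2/b}\Bigl(\frac1b-\frac1a\Bigr)\geq0 .
\end{equation*}
Since $s(v)\leq v$, it follows that $Q'-Q^2/a\geq E_0+V^\sharp$.

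Finally, $Q$ is bounded, $Q(0)=0$ and $f^\sharp(L)=0$. Integration by parts gives
\begin{equation*}
0\leq\int_0^La\Bigl((f^\sharp)'+\frac{Qf^\sharp}{a}\Bigr)^2
=\int_D|\nabla u|^2-\int_0^L\Bigl(Q'-\frac{Q^2}{a}\Bigr)(f^\sharp)^2 .
\end{equation*}
Hence $\int_D|\nabla u|^2\geq E_0\int_Du^2+\int_0^LV^\sharp(f^\sharp)^2$. The Hardy--Littlewood inequality \cite[Theorem~3.4]{LL} gives \eqref{eq:potential}.
\end{proof}

\begin{corollary}\label{cor:sobolev}
Let $2<p<\infty$, with $p\leq2d/(d-2)$ if $d\geq3$. Let $E\in\R$ and $C>0$. If
\begin{equation*}
\|\nabla u\|_2^2\geq C\|u\|_p^2+E\|u\|_2^2
\end{equation*}
holds on $H_0^1(B_\Omega)$, then it holds on $H_0^1(\Omega)$.
\end{corollary}

\begin{proof}
Take $u\in C_c^\infty(\Omega)$ with $\|u\|_p=1$, and put $V=C|u|^{p-2}$. Then $\|V^*\|_{p/(p-2)}=C$. H\"older's inequality gives $\int V^*w^2\leq C\|w\|_p^2$ for all $w\in H_0^1(B_\Omega)$, so $E_0\geq E$. Since $\int Vu^2=C$, the claim follows from \eqref{eq:potential}.
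\end{proof}

\begin{remark}
For $E=0$ this is an inequality of Kohler-Jobin type, in which $\lambda_1$ plays the role that the torsional rigidity has in \cite{KJ1,Brasco}. To first order in a weak potential, Theorem~\ref{thm:potential} reduces to Chiti's comparison of normalized ground states \cite{Chiti}.
\end{remark}

\section{Monotonicity of the equivalent radius}\label{sec:radius}

We return to the setting of Subsection~\ref{sec:weyl}. Fix $E<\lambda_1(\Omega)$ and write
\begin{equation*}
g=g_E,\qquad \alpha=M_y^\Omega(E),\qquad R=R_y(E).
\end{equation*}
The functions $\mu,r,m,\Phi$ now refer to $f=g$. The divergence theorem gives
\begin{equation}\label{eq:flux}
\Phi(t)=1+E\int_{\{g>t\}}g=1+E\Bigl(t\mu(t)+\int_t^\infty\mu\Bigr),\qquad \Phi'=-Etm,
\end{equation}
and we use this formula to define $\Phi$ at all $t>0$. Being monotone, and positive at regular values, $\Phi$ is positive everywhere. By \eqref{eq:pole}, for large $t$ the set $\{g>t\}$ lies between two balls centred at $y$ whose radii $\rho$ satisfy $N(\rho)=t-\alpha+o(1)$. Consequently,
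\begin{equation}\label{eq:asymptotics}
N(r(t))=t-\alpha+o(1),\qquad \Phi(t)=1+O(t^{-2}),\qquad t\to\infty .
\end{equation}

\subsection{Nonpositive energies}
A hat denotes the same quantities for the Green function $\hat g$ of $B_R$, with pole at the origin and at the same energy $E$.

\begin{lemma}\label{lem:levels}
If $E\leq0$, then $\mu\geq\hat\mu$, $\Phi\leq\hat\Phi$ and $m\geq\hat m$ almost everywhere on $(0,\infty)$.
\end{lemma}

\begin{proof}
By \eqref{eq:iso}, $\frac{d}{dt}N(r(t))=m/A(r)\geq1/\Phi$. Integration from $t$ to $\infty$, using \eqref{eq:asymptotics}, gives
\begin{equation}\label{eq:integrated}
N(r(t))\leq t-\alpha-\int_t^\infty\Bigl(\frac1\Phi-1\Bigr),
\end{equation}
and equality holds for a centred ball.

Take $R'<R$, and mark the quantities for $B_{R'}$ with a tilde, so that $\tilde\alpha=M_{R'}(E)<\alpha$. By \eqref{eq:asymptotics}, $r>\tilde r$ for large $t$. Suppose that there is a largest $t_1>0$ with $r(t_1)=\tilde r(t_1)$. Since $E\leq0$, \eqref{eq:flux} gives $\Phi\leq\tilde\Phi$ on $[t_1,\infty)$. Then \eqref{eq:integrated} yields
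\begin{equation*}
0=N(r(t_1))-N(\tilde r(t_1))\leq\tilde\alpha-\alpha<0,
\end{equation*}
a contradiction. Hence $r>\tilde r$ everywhere, and $\mu\geq\hat\mu$ follows as $R'\uparrow R$. Now \eqref{eq:flux} gives $\Phi\leq\hat\Phi$, and \eqref{eq:iso} gives $m\geq A(r)/\Phi\geq A(\hat r)/\hat\Phi=\hat m$.
\end{proof}

\begin{proposition}\label{prop:transplant}
Let $E\leq0$, $R=R_y(E)$ and $\beta\in\R$. If $\nu_n(\beta,R)\geq E$, then
\begin{equation*}
e_n(\beta;\Omega,y)\leq\nu_n(\beta,R).
\end{equation*}
\end{proposition}

\begin{proof}
For $F\in C_c^\infty(0,\infty)$ and $\xi\in\R$, put
\begin{equation*}
u=F(g)+\xi g,\qquad \hat u=F(\hat g)+\xi\hat g,\qquad U(t)=F(t)/t .
\end{equation*}
A point has zero capacity, so the functions $\hat u$ are a core for the radial part of the form on $B_R$.

We have $(F')^2=(tU^2)'+t^2(U')^2$. By \eqref{eq:flux}, $\int(tU^2)'\Phi=E\int F^2m$. Thus \eqref{eq:coarea} and \eqref{eq:form} give
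\begin{equation*}
\mathfrak h_\beta[u]-E\|u\|_2^2=\int_0^\infty t^2(U')^2\Phi\,dt+(\beta-\alpha)\xi^2,
\qquad
\|u\|_2^2=\int_0^\infty t^2(U+\xi)^2m\,dt .
\end{equation*}
The same formulas hold for $\hat u$, with the same $\alpha$. By Lemma~\ref{lem:levels}, the linear map $\hat u\mapsto u$ does not increase the first quantity and does not decrease the second. In particular, it is injective.

Given $\Lambda>\nu_n(\beta,R)$, choose an $n$-dimensional subspace of the core on which $\mathfrak h_\beta[\hat u]\leq\Lambda\|\hat u\|_2^2$. Since $\Lambda>E$, on its image we have
\begin{equation*}
\mathfrak h_\beta[u]-E\|u\|_2^2\leq(\Lambda-E)\|\hat u\|_2^2\leq(\Lambda-E)\|u\|_2^2 .
\end{equation*}
The min--max principle gives $e_n(\beta;\Omega,y)\leq\Lambda$.
\end{proof}

\subsection{Positive energies}
When $E>0$, a larger level set also carries a larger flux, and the proof of Lemma~\ref{lem:levels} breaks down. We match level sets as in Theorem~\ref{thm:potential}.

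\begin{proposition}\label{prop:positive}
Let $0<E<E'<\min\{\lambda_1(\Omega),\lambda_1(B_R)\}$, where $R=R_y(E)$. Then
\begin{equation*}
M_y^\Omega(E')\geq M_R(E').
\end{equation*}
\end{proposition}

\begin{proof}
Let $X:=-\nabla g_{E'}/g_{E'}$, so that $\operatorname{div}X=E'+|X|^2$ in $\Omega\setminus\{y\}$. Near $y$ the function $|X|^2$ is integrable, and the flux of $X$ through small spheres tends to zero. Hence, at regular values $t$ of $g$,
\begin{equation*}
Z(t):=\int_{\{g>t\}}\bigl(E'+|X|^2\bigr)=\int_{\{g=t\}}X\cdot\mathbf n ,
\end{equation*}
where $\mathbf n$ is the outer normal. The coarea formula and the Cauchy--Schwarz inequality give $-Z'\geq E'm+Z^2/\Phi$. The positive increasing functions $\eta:=t/\Phi$ and $Y:=1/Z$ therefore satisfy
\begin{equation}\label{eq:riccati}
\eta'=\frac{1+Ea\eta^2}{\Phi},\qquad Y'\geq\frac{1+E'aY^2}{\Phi},\qquad a:=m\Phi .
\end{equation}
Since $\Phi\geq1$, we have $\eta(0+)=0$. We claim that, as $t\to\infty$,
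\begin{equation}\label{eq:limits}
\eta(t)=t+o(1),\qquad Y(t)=t+c+o(1),\qquad c:=M_y^\Omega(E')-\alpha .
\end{equation}
The first relation follows from \eqref{eq:asymptotics}. For the second, \eqref{eq:pole} shows that, for every $\varepsilon>0$ and large $t$,
\begin{equation*}
\{g_{E'}>t+c+\varepsilon\}\subset\{g>t\}\subset\{g_{E'}>t+c-\varepsilon\}.
\end{equation*}
The integral of $E'+|X|^2$ over $\{g_{E'}>\tau\}$ is $\tau^{-1}$ times the flux \eqref{eq:flux} for $g_{E'}$. Its reciprocal is $\tau+o(1)$, and \eqref{eq:limits} follows.

Let $\eta_0(\rho)$ and $Y_0(\rho)$ be the corresponding functions for the centred ball $B_R$, written in terms of the radius $\rho\in(0,R)$ of the level set. They vanish at $\rho=R$ and satisfy
\begin{equation}\label{eq:riccati-radial}
\frac{d\eta_0}{d\rho}=-\frac{1+EA\eta_0^2}{\sqrt A},\qquad
\frac{dY_0}{d\rho}=-\frac{1+E'AY_0^2}{\sqrt A}.
\end{equation}
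As $\rho\downarrow0$, we have $\eta_0=N(\rho)+\alpha+o(1)$ and $Y_0=N(\rho)+M_R(E')+o(1)$. In particular, $\eta_0$ is a decreasing bijection onto $(0,\infty)$. Define $\rho(t)$ by
\begin{equation*}
\eta_0(\rho(t))=\eta(t).
\end{equation*}

We first show that $\rho(t)\leq r(t)$. This is clear when $r(t)\geq R$. On the half-line where $r(t)<R$, let $D(t)=\eta(t)-\eta_0(r(t))$. By \eqref{eq:iso}, \eqref{eq:riccati} and \eqref{eq:riccati-radial},
\begin{equation*}
D'=\frac1\Phi-\frac{m}{A(r)}+Em\bigl(\eta+\eta_0(r)\bigr)D\leq Em\bigl(\eta+\eta_0(r)\bigr)D .
\end{equation*}
Moreover, $D(\infty)=0$ by \eqref{eq:asymptotics}. The coefficient of $D$ is integrable at infinity, because $\int tm\,dt=\int g<\infty$. Lemma~\ref{lem:gronwall}, applied from $t=\infty$, gives $D\geq0$. Hence $\rho\leq r$, and
\begin{equation*}
b:=A(\rho(t))\leq a .
\end{equation*}

Next, \eqref{eq:riccati} gives $(Y-\eta)'\geq Em(Y+\eta)(Y-\eta)$, and $Y-\eta$ has a nonnegative limit at zero. Thus $Y\geq\eta$ by Lemma~\ref{lem:gronwall}, and so $E'Y^2\geq E\eta^2$. It follows that
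\begin{equation*}
Y'\geq\eta'\,\frac{1+E'aY^2}{1+Ea\eta^2}\geq\eta'\,\frac{1+E'bY^2}{1+Eb\eta^2}.
\end{equation*}
By \eqref{eq:riccati-radial}, the function $\hat Y(t):=Y_0(\rho(t))$ satisfies
\begin{equation*}
\hat Y'=\eta'\,\frac{1+E'b\hat Y^2}{1+Eb\eta^2},\qquad \hat Y(0+)=0 .
\end{equation*}
Here $b\leq A(R)$, and $\eta'$ is integrable on bounded intervals. Subtracting and applying Lemma~\ref{lem:gronwall}, we obtain $Y\geq\hat Y$. As $t\to\infty$, we have $Y-\eta\to M_y^\Omega(E')-\alpha$ and $\hat Y-\eta\to M_R(E')-\alpha$. This proves the proposition.
\end{proof}

\subsection{Monotonicity and rigidity}

\begin{theorem}\label{thm:radius}
Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded Lipschitz domain, and let $y\in\Omega$.
\begin{enumerate}
\item[(i)] The function $R_y$ is nondecreasing on $(-\infty,\lambda_1(\Omega))$, and $R_y\leq R_\Omega$.
\item[(ii)] If $\Omega$ is not a ball centred at $y$, then $R_y$ is strictly increasing, and $R_y<R_\Omega$.
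\end{enumerate}
\end{theorem}

\begin{proof}
Let $R=R_y(E)$ and $E<E'<\min\{\lambda_1(\Omega),\lambda_1(B_R)\}$. We claim that
\begin{equation}\label{eq:main}
M_R(E')\leq M_y^\Omega(E').
\end{equation}
For $E>0$ this is Proposition~\ref{prop:positive}. For $E\leq0$, take $\beta=M_R(E')$, so that $\nu_1(\beta,R)=E'$. Proposition~\ref{prop:transplant} gives $e_1(\beta;\Omega,y)\leq E'$, which is equivalent to \eqref{eq:main}.

The left side of \eqref{eq:main} tends to $+\infty$ as $E'\uparrow\lambda_1(B_R)$. Hence $\lambda_1(B_R)\geq\lambda_1(\Omega)$, that is, $R\leq R_\Omega$. Thus \eqref{eq:main} holds for all $E'\in(E,\lambda_1(\Omega))$, and it says that $R_y(E')\geq R$. This proves (i).

Suppose that $R_y$ takes the same value $R$ at two energies. By (i), $M_y^\Omega=M_R$ on an interval. By analyticity they agree on all of $(-\infty,\lambda_1(\Omega))$. At $E=0$, \eqref{eq:derivative} gives $\int t^2m=\int t^2\hat m$. Lemma~\ref{lem:levels} then forces $m=\hat m$ almost everywhere, and so $\mu=\hat\mu$. Since $\Phi=\hat\Phi=1$, equality holds in \eqref{eq:iso} at some regular value $t$.

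The set $\{g_0>t\}$ is therefore a ball. Its Green function with pole $y$ is $g_0-t$, and this has constant normal derivative. By the formula for the Poisson kernel, $y$ is the centre of that ball. So $g_0=N(|\cdot-y|)+\alpha$ near $y$, and by analytic continuation in all of $\Omega\setminus\{y\}$. As $g_0$ is positive in $\Omega$ and vanishes on $\partial\Omega$, the domain is a ball centred at $y$. This proves the strict monotonicity, and $R_y<R_\Omega$ follows from (i).
\end{proof}

\section{Sharp inequalities}\label{sec:sharp}

\subsection{The Brezis--Nirenberg threshold}
We use two published results.

\begin{itemize}
\item[(a)] For a ball in $\R^3$, $\lambda_*=\lambda_1/4$ \cite{BN}.
\item[(b)] If $\Omega\subset\R^3$ is a smooth bounded domain and $\lambda<\lambda_1(\Omega)$, then $\lambda>\lambda_*(\Omega)$ if and only if $M_y^\Omega(\lambda)>0$ for some $y\in\Omega$ \cite{Druet}.
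\end{itemize}

The second result is needed only for the case of equality.

\begin{theorem}\label{thm:BN}
For every open set $\Omega\subset\R^3$,
\begin{equation}\label{eq:BN}
\int_\Omega|\nabla u|^2\geq S\Bigl(\int_\Omega u^6\Bigr)^{1/3}+\frac{\lambda_1(\Omega)}4\int_\Omega u^2,
\qquad u\in H_0^1(\Omega).
\end{equation}
If $\Omega$ is a smooth bounded domain, then $\lambda_*(\Omega)=\lambda_1(\Omega)/4$ if and only if $\Omega$ is a ball.
\end{theorem}

\begin{proof}
Write $\lambda_1=\lambda_1(\Omega)$. If $\lambda_1=0$, then \eqref{eq:BN} is the Sobolev inequality. Otherwise, \eqref{eq:BN} follows from (a) and Corollary~\ref{cor:sobolev}.

Let $\Omega$ be a smooth bounded domain that is not a ball. Since $R_\Omega=\pi/\sqrt{\lambda_1}$, Theorem~\ref{thm:radius} and \eqref{eq:ball} give
\begin{equation*}
M_y^\Omega(\lambda_1/4)<M_{R_\Omega}(\lambda_1/4)=0,\qquad y\in\Omega .
\end{equation*}
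For $0\leq E\leq\lambda_1/2$, the resolvent identity gives $\|g_E\|_2\leq2\|g_0\|_2$, and $0<g_0\leq N(|\cdot-y|)$. By \eqref{eq:derivative}, $M_y^\Omega$ is Lipschitz on $[0,\lambda_1/2]$, uniformly in $y$.

As in \cite{NRS}, we compare $\Omega$ with the complement of an exterior tangent ball, of a fixed radius $\rho_*$. With $\delta=\operatorname{dist}(y,\partial\Omega)$, this gives
\begin{equation*}
M_y^\Omega(0)\leq-\frac{\rho_*}{4\pi\delta(2\rho_*+\delta)} .
\end{equation*}
Hence the continuous function $y\mapsto M_y^\Omega(\lambda_1/4)$ tends to $-\infty$ at the boundary, and its maximum is negative. By the uniform Lipschitz bound, $\sup_yM_y^\Omega(\lambda)<0$ for some $\lambda>\lambda_1/4$. By (b), $\lambda_*(\Omega)\geq\lambda>\lambda_1/4$. The converse is (a).
\end{proof}

\begin{remark}
Theorem~\ref{thm:BN} concerns the threshold of the minimization problem. It does not exclude positive solutions of higher energy below $\lambda_1/4$, which exist, for example, on annuli \cite{BN}.
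\end{remark}

\subsection{The principal eigenvalue of a point interaction}

\begin{theorem}\label{thm:FK}
Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded Lipschitz domain, and let $y\in\Omega$ and $\alpha\in\R$. Then
\begin{equation*}
e_1(\alpha;\Omega,y)\geq e_1(\alpha;B_\Omega,0)\geq e_1(\alpha;\Omega^*,0).
\end{equation*}
The first inequality is strict unless $\Omega$ is a ball centred at $y$. In particular, up to translations, the centred ball is the only minimizer at fixed volume.
\end{theorem}

\begin{proof}
Let $E=e_1(\alpha;\Omega,y)$. By the definition of the equivalent radius, $E=\nu_1(\alpha,R_y(E))$. Theorem~\ref{thm:radius} gives $R_y(E)\leq R_\Omega$, strictly unless $\Omega$ is a ball centred at $y$. The classical Faber--Krahn inequality gives $B_\Omega\subset\Omega^*$. Now apply Lemma~\ref{lem:ball}(ii).
\end{proof}

\subsection{The fundamental gap}
As in the Payne--P\'olya--Weinberger problem, we normalize by fixing the lowest eigenvalue. We use the theorem of Ashbaugh and Benguria \cite{AB}, which states that $\lambda_2(\Omega)\leq\lambda_2(B_\Omega)$ for every bounded domain.

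\begin{theorem}\label{thm:gap}
Let $\Omega\subset\R^d$, $d\in\{2,3\}$, be a bounded Lipschitz domain, and let $y\in\Omega$ and $\alpha\in\R$. There is a unique $R>0$ with $e_1(\alpha;B_R,0)=e_1(\alpha;\Omega,y)$, and for this radius
\begin{equation*}
e_2(\alpha;\Omega,y)\leq e_2(\alpha;B_R,0).
\end{equation*}
Equality holds if and only if $\Omega=y+B_R$.
\end{theorem}

\begin{proof}
With $E=e_1(\alpha;\Omega,y)$, the radius is $R=R_y(E)$. Equality is clear for a ball centred at $y$, so assume that $\Omega$ is not such a ball. By Theorem~\ref{thm:radius}, $R<R_\Omega$. Hence
\begin{equation}\label{eq:dipole}
e_2(\alpha;\Omega,y)\leq\lambda_2(\Omega)\leq\lambda_2(B_\Omega)<\lambda_2(B_R).
\end{equation}
If $E\geq0$, Lemma~\ref{lem:ball} gives $e_2(\alpha;B_R,0)=\lambda_2(B_R)$, and the proof is complete.

If $E<0$, Theorem~\ref{thm:radius} gives $R<R_y(0)$. Since $\nu_2(\alpha,R_y(0))>0$, we may apply Proposition~\ref{prop:transplant} at energy zero. With Lemma~\ref{lem:ball}(ii), it yields
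\begin{equation*}
e_2(\alpha;\Omega,y)\leq\nu_2(\alpha,R_y(0))<\nu_2(\alpha,R).
\end{equation*}
Together with \eqref{eq:dipole} and Lemma~\ref{lem:ball}(i), this proves the strict inequality.
\end{proof}

\begin{remark}
One may also fix $\lambda_1(\Omega)$. If $e_1(\alpha;B_\Omega,0)\geq0$, then Lemma~\ref{lem:ball} gives $e_2(\alpha;\Omega,y)\leq\lambda_2(B_\Omega)=e_2(\alpha;B_\Omega,0)$. By Theorem~\ref{thm:FK}, the centred ball is then the only maximizer of $e_2-e_1$ with this normalization as well.
\end{remark}

\appendix

\section{Auxiliary results}\label{app}

\subsection{A comparison lemma}

\begin{lemma}\label{lem:gronwall}
Let $D$ be locally absolutely continuous on $(t_0,t_1)$, where $t_1\leq\infty$, and let $c$ be locally integrable there. Each of the following conditions implies $D\geq0$.
\begin{enumerate}
\item[(i)] $D'\geq cD$ almost everywhere, $c$ is integrable near $t_0$, and $\liminf_{t\to t_0}D\geq0$.
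\item[(ii)] $D'\leq cD$ almost everywhere, $c$ is integrable near $t_1$, and $\liminf_{t\to t_1}D\geq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i), $D(t)\exp(-\int_{t_0}^tc)$ is nondecreasing. In case (ii), $D(t)\exp(\int_t^{t_1}c)$ is nonincreasing.
\end{proof}

\subsection{The spectrum of the centred ball}

\begin{proof}[Proof of Lemma~\ref{lem:ball}]
The interaction does not act on the orthogonal complement of the radial functions, where the lowest eigenvalue is $\lambda_2(B_R)$. No radial Dirichlet eigenfunction vanishes at the origin. Hence the radial eigenvalues are exactly the roots of $M_R(E)=\alpha$, and the poles of $M_R$ are the radial Dirichlet eigenvalues. Below the first pole, and between consecutive poles, $M_R$ increases from $-\infty$ to $+\infty$ with positive derivative. This gives (i). Since $\partial_RM_R>0$, the implicit function theorem gives (ii).

For (iii), the hypothesis means that $\alpha\geq M_R(0)=-N(R)$. The number $\lambda_2(B_R)=k^2$ lies between the first two poles. It therefore suffices to show that $M_R(k^2)\leq-N(R)$.

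If $d=3$, then $\tan kR=kR$, and \eqref{eq:ball} gives $M_R(k^2)=-1/(4\pi R)$.

If $d=2$, then $kR=j_{1,1}=3.83\ldots$, and
\begin{equation*}
M_R(k^2)+N(R)=-\frac{\log(j_{1,1}/2)+\gamma_{\mathrm E}}{2\pi}+\frac{Y_0(j_{1,1})}{4J_0(j_{1,1})} .
\end{equation*}
The first term is negative. The first two zeros of $J_0$ are $2.40\ldots$ and $5.52\ldots$, and those of $Y_0$ are $0.89\ldots$ and $3.95\ldots$. Thus $J_0(j_{1,1})<0<Y_0(j_{1,1})$, and the second term is negative as well.
\end{proof}

\end{document}
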